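\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\LV}{LV}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dbl}{dbl}
\DeclareMathOperator{\wt}{wt}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bmu}{{\boldsymbol\mu}}

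\title{Real Hilbert schemes and symmetric braids:\\ $q,t$-combinatorics at $qt=-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dihedral sieving evaluates $q,t$-characters at the eigenvalues of a rotation ($qt=1$) or of a reflection ($qt=-1$). The first case is governed by the HOMFLY polynomial, which by Maulik's theorem computes Euler characteristics of Hilbert schemes of plane curve singularities. We show that the second case is governed by real geometry. Our main result is a real analog of the Oblomkov--Shende formula. For every reduced real plane curve singularity, the Euler characteristics of the real Hilbert schemes, and of their flag versions, are the coordinates of the link in an equivariant skein module. We identify this module with the ring of symmetric functions, where the full twist acts as $\nabla$ at $qt=-1$.
\end{abstract}

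\section{Introduction}

\subsection{Reflections in $q,t$-dihedral sieving}

Josuat-Verg\`es~\cite{JV} conjectures that the dihedral character on the homology of cluster parking functions comes from $\nabla e_n$, the bigraded character of diagonal coinvariants~\cite{Hai}. Up to a sign, one substitutes for $q$ and $t$ the eigenvalues of an isometry of the plane.

A rotation has $qt=1$, and this specialization is understood far beyond $\nabla e_n$. That function belongs to the curve $y^n=x^{n+1}$, and every plane curve singularity has a similar one. At $qt=1$ it becomes the class of the link in the HOMFLY skein module~\cite{MS}. In turn, the HOMFLY polynomial of the link is a generating function for Euler characteristics of Hilbert schemes of the singularity. This was conjectured by Oblomkov and Shende~\cite{OS} and proved by Maulik~\cite{Mau}.

A reflection has $qt=-1$. Euler numbers appear there~\cite{CJV}, but to our knowledge no comparable theory was available. The goal of this work is to provide it, along the whole hyperbola $qt=-1$ and for all singularities. Our subject is this specialization: we do not study the complex of cluster parking functions.

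\subsection{Symmetric braids and the operator $\nabla$}

A {\it symmetric braid} is a closed braid in $S^1\times\C$ that is invariant under $(x,y)\mapsto(\bar x,\bar y)$. We take it up to isotopy through such braids, and draw it by projecting $y$ to its real part. Let $\K=\mathbb{Q}(t)$. The {\it skein module} $\Sk=\bigoplus_n\Sk_n$ is the $\K$-span of symmetric braids, graded by the number of strands, modulo the relations
\begin{equation}\label{eq:skein}
 L_{++}-L_{--}=(t-t^{-1})L_{00},\qquad L_++L_-=(1-t)L_0 .
\end{equation}
The first relation changes or smooths two crossings exchanged by the symmetry. The second changes or smooths one crossing preserved by the symmetry. Placing braids side by side makes $\Sk$ an algebra. Let $U_k$ be the braid $x=y^k$, and let $\Lambda_\K$ be the ring of symmetric functions over $\K$.

\begin{theo}\label{theo:skein}
There is an algebra isomorphism $\iota:\Lambda_\K\to\Sk$ with $\iota(e_k)=(1-t)U_k$. It identifies $\nabla|_{q=-1/t}$ with the full twist $(x,y)\mapsto(x,xy)$.
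\end{theo}

In particular, $\iota(\nabla e_n|_{q=-1/t})$ is $1-t$ times the $(n,n+1)$ torus knot. So the relations~\eqref{eq:skein} compute the character of diagonal coinvariants at every matrix of determinant $-1$.

\subsection{A real Oblomkov--Shende formula}

A {\it real curve} $C$ is given by a squarefree monic polynomial $f\in\R\{x\}[y]$ of degree $n$. Put $\OO_C=\R[[x]][y]/(f)$. Every reduced real plane curve germ has this form in suitable coordinates. The {\it link} $L_C=\{f=0,\ |x|=\varepsilon\}$ is a symmetric braid. Let $\delta$ be the codimension of $\OO_C$ in its normalization, and let $\gamma$ be the number of conjugate pairs of nonreal branches.

For a partition $\mu$ of $n$, let $C^{[\ell]}_\mu$ be the projective variety of chains of ideals
\[
 I=I_0\supset I_1\supset\dots\supset I_s=xI,\qquad \dim\OO_C/I=\ell,\quad \dim I_{j-1}/I_j=\mu_j .
\]
For $\mu=(n)$ this is the Hilbert scheme $C^{[\ell]}$. Define a symmetric function $\Psi_C$ of degree $n$ by
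\begin{equation}\label{eq:Psi}
 \langle\Psi_C,e_\mu\rangle=\sum_{\ell\geq0}t^\ell\,\chi\big(C^{[\ell]}_\mu(\R)\big).
\end{equation}
Here and below, $\chi$ is the Euler characteristic with compact support.

\begin{theo}\label{theo:main}
For every real curve $C$, we have $\Psi_C\in\Lambda_\K$ and
\[
 \iota(\Psi_C)=(-t)^{\delta-\gamma}\,L_C .
\]
\end{theo}

Let $\tr:\Sk\to\K[v]$ be the algebra morphism that sends each unknot $U_k$ to $(1-v)/(1-t)$. For ordinary closed braids, the same recipe defines the HOMFLY polynomial up to normalization.

\begin{coro}\label{coro:OS}
Suppose that $f(0,y)=y^n$. Let $C^{[\ell],r}\subset C^{[\ell]}$ be the locus of ideals whose minimal number of generators is $r$. Then
\[
 \sum_{\ell,r}t^\ell(1-v)^{\lceil r/2\rceil}(1+v)^{\lfloor r/2\rfloor}\,\chi\big(C^{[\ell],r}(\R)\big)=(-t)^{\delta-\gamma}\tr(L_C).
\]
\end{coro}

For example, the cusp $y^2=x^3$ has one ideal with two generators in each colength $\ell\geq1$, and an affine line of principal ideals for each $\ell\geq2$. So the left-hand side is $\frac{1-v}{1-t}(1+vt-t^2)$. The relations~\eqref{eq:skein} give $L_C=(1-t)U_1^2+(t-1-t^{-1})U_2$, so the right-hand side is the same.

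The symmetry matters. Both real nodes have the Hopf link, but $\sum_\ell t^\ell\chi(C^{[\ell]}(\R))$ is $\frac{1-t-t^2}{(1-t)^2}$ for $y^2=x^2$ and $\frac{1+t-t^2}{1-t^2}$ for $y^2=-x^2$.

\begin{rema}
Suppose that $P$ is an invariant of symmetric links in $S^3$, equal to $(\alpha+\alpha^{-1})/(1-t)$ on the unknot, such that
\[
 \alpha^2P_{++}-\alpha^{-2}P_{--}=(t-t^{-1})P_{00},\qquad \alpha P_++\alpha^{-1}P_-=(1-t)P_0 .
\]
Then $\alpha^{\mathrm{writhe}-n}P$ factors through $\Sk_n$. Products of the $U_k$ are trivial links, so by Theorem~\ref{theo:skein} it equals $\tr$ at $v=-\alpha^{-2}$. An equivariant HOMFLY polynomial, characterized by equivariant skein relations, has been constructed by Collari and Lisca~\cite{CL}. We do not use their theorem, and we have not matched their conventions with ours.
\end{rema}

We prove Theorem~\ref{theo:main} by showing that both sides obey the same recursion on Newton polygons. For Hilbert schemes this passes through a count of ideals over finite fields, for which we claim no priority. The recursion was found by Kivinen and Tsai~\cite{KT} for orbital integrals, and its two-parameter form is in line with the conjectures of~\cite{ORS,CD,KTr}. See~\cite{Ob,Mot} for recent related work on lattice counts and Quot schemes. We include a proof because we need Hilbert schemes of curves with nonsplit branches. The results that we believe to be new are the three stated above.

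\subsection{Organization}

Section~\ref{sec:ops} reviews the shuffle algebra and defines the recursion. Theorem~\ref{theo:skein} is proved in Section~\ref{sec:skein}, and $L_C$ is computed in Section~\ref{sec:links}. Sections~\ref{sec:hecke} and~\ref{sec:count} count ideals over finite fields. Section~\ref{sec:real} passes to real points and completes the proofs, and Section~\ref{sec:final} gives some perspective.

\section{Operators and the Newton recursion}\label{sec:ops}

\subsection{Macdonald polynomials}

Let $\Lambda$ be the ring of symmetric functions over $\mathbb{Q}(q,t)$, with the notation of~\cite{Mac}. Put
\[
 Q=(qt)^{-1},\qquad M_r=(1-q^r)(1-t^r).
\]
The vertex operators $D_j$ are determined by
\begin{equation}\label{eq:D}
 D_j1=e_j,\qquad [D_j,p_r]=(-1)^rM_rD_{j+r}.
\end{equation}
Give the box in row $i$ and column $j$ the weight $t^{j-1}q^{i-1}$, and index the modified Macdonald polynomials $\tilde H_\lambda$ accordingly. The operator $\nabla$ multiplies $\tilde H_\lambda$ by the product of the weights in $\lambda$. Let $\pi_\lambda$ be the projection on $\tilde H_\lambda$.

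For a standard skew tableau $\sT=(\lambda^0\subset\dots\subset\lambda^n)$, let $z_i$ be the weight of the box $\lambda^i/\lambda^{i-1}$. For $\bc\in\Z^n$, define
\begin{equation}\label{eq:E}
 \Pi_\sT=\pi_{\lambda^n}e_1\pi_{\lambda^{n-1}}\cdots e_1\pi_{\lambda^0},\qquad
 E_\bc=\sum_\sT\frac{z_1^{c_1}\cdots z_n^{c_n}}{\prod_{i<n}(1-qt\,z_i/z_{i+1})}\,\Pi_\sT .
\end{equation}

We will specialize $(q,t)$ to $(-t^{-1},t)$ and to $(t^{-2},t^2)$. The norms and Pieri coefficients of the $\tilde H_\lambda$ are ratios of products of factors $t^i-q^j$, with $i,j\geq0$ not both zero. So in both cases the $\tilde H_\lambda$ remain a basis, and $\Pi_\sT\neq0$. The denominators in~\eqref{eq:E} remain nonzero, because consecutive boxes lie on different diagonals.

\subsection{Negu\c{t}'s construction}

Let $\Sh_m$ be the space of functions $p(z_1,\dots,z_m)/\prod_{i\neq j}(1-z_i/z_j)$, where $p$ is a symmetric Laurent polynomial that satisfies the {\it wheel conditions}: $p=0$ whenever $\{z_1/z_2,z_2/z_3,z_3/z_1\}=\{q,t,Q\}$. The {\it shuffle algebra} is $\Sh=\bigoplus_m\Sh_m$, with the product
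\[
 P*P'=\frac1{m!\,m'!}\Sym\Big[P(z_1,\dots,z_m)P'(z_{m+1},\dots,z_{m+m'})\prod_{i\leq m<j}\zeta(z_i/z_j)\Big].
\]
Here $\Sym$ is the sum over all orderings of the variables, and
\[
 \zeta(w)=\frac{(1-qw)(1-tw)(1-Qw)}{(1-w)^3}.
\]

A {\it slope} is a rational number $u=a/b$, always in lowest terms with $b>0$. Let $\BB_u$ be spanned by the $P\in\Sh_m$, homogeneous of degree $um$, for which all the limits
\[
 \lim_{\Omega\to\infty}\Omega^{-uk}P(z_1,\dots,z_{m-k},\Omega z_{m-k+1},\dots,\Omega z_m)
\]
exist. The sum of these limits, read as tensors, is a coproduct $\Delta_u$. We use the following results of~\cite{BS,Ne1}. For the last item, see also~\cite{Ne2,BH1,BH2}.

\begin{theo}[Burban and Schiffmann, Negu\c{t}]\label{theo:negut}\leavevmode
\begin{enumerate}
\item The algebra $\Sh$ is generated by the $z^k\in\Sh_1$.
\item Each $\BB_u$ is a polynomial algebra on primitive elements, one in $\Sh_{db}$ for each $d\geq1$. Multiplication in increasing order of slopes is an isomorphism $\bigotimes_u\BB_u\to\Sh$.
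\item Let $(z^{k_1}*\dots*z^{k_m},P)$ be the coefficient of $z_1^{k_1}\cdots z_m^{k_m}$ in $P/\prod_{i<j}\zeta(z_i/z_j)$, expanded for $|z_1|\ll\dots\ll|z_m|$. This defines a nondegenerate symmetric form on $\Sh$. Under the isomorphism above, it is the tensor product of bialgebra pairings on the $\BB_u$.
\item The assignment $z^k\mapsto D_k$ extends to an antimorphism $D:\Sh\to\operatorname{End}(\Lambda)$. For $u>0$ there is a bialgebra isomorphism $\psi_u:\Lambda\to\BB_u$ such that $\varphi_u:=D\circ\psi_u$ satisfies
\begin{equation}\label{eq:phi}
 \varphi_u(e_d)=E_\bc,\qquad (n,m)=(da,db),\quad c_i=\lceil im/n\rceil-\lceil(i-1)m/n\rceil .
\end{equation}
In the Schur basis, this operator has entries in $\Z[q,t]$. For an integer $j\geq1$, we have $\varphi_j(e_1)=D_j$.
\end{enumerate}
\end{theo}

Conventions for the form vary in the literature. With ours, $(P*P',P'')=(P\otimes P',P''/\prod\zeta)$, where the product is over mixed pairs and the variables of $P'$ are large. If $P'$ has the largest slope involved, only the limit defining $\Delta_u$ contributes. Together with symmetry, this gives the factorization in item~3.

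Put
\[
 \Gamma_m=\prod_{i<j}\frac{(1-Qz_i/z_j)(1-qt\,z_i/z_j)}{(1-z_i/z_j)^2}.
\]
By~\eqref{eq:D}, $D_{k_m}\cdots D_{k_1}1$ is the coefficient of $z_1^{k_1}\cdots z_m^{k_m}$ in $\prod_i(\sum_ke_kz_i^k)\cdot\Gamma_m/\prod_{i<j}\zeta(z_i/z_j)$. So for $P\in\Sh_m$,
\begin{equation}\label{eq:grid}
 \langle D(P)1,e_\mu\rangle=\big(P,\,h_\mu(z)\Gamma_m\big).
\end{equation}

\begin{lemm}\label{lemm:eps}
Let $\epsilon(F)=(\omega F)[1-t]$. If $G$ has degree $d$ and $(n,m)=(da,db)$, then
\[
 \epsilon(\varphi_u(G)1)=q^{(mn-m-n+d)/2}\epsilon(G).
\]
\end{lemm}

\begin{proof}
By Macdonald's evaluation formula, $\epsilon(\tilde H_\lambda)$ is the product of $z-t$ over the weights $z$ of $\lambda$. So only columns contribute to~\eqref{eq:E}. For $F$ of degree $k$ we get
\[
 \epsilon(E_\bc F)=(1-t)\,q^{\sum_ic_i(k+i-1)}\epsilon(F).
\]
For the sequence in~\eqref{eq:phi}, the exponent is $mk+(mn-m-n+d)/2$. Since $\epsilon(e_d)=1-t$, the result follows for each $G=e_\mu$.
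\end{proof}

\subsection{Newton's construction}

Let $k$ be $\R$, $\C$ or a finite field. A {\it curve} over $k$ is given by a squarefree monic $f\in k[[x]][y]$, convergent when $k$ is $\R$ or $\C$. It is {\it centered} if $f(0,y)=y^n$ and $y\nmid f$.

The ring $\OO_C$ is a product of local rings, which we call the {\it points} of $C$. After a translation $y\mapsto y+y_0+x^N$, each point is a centered curve over its residue field. Translations change neither the Hilbert schemes nor the braid.

Let $C$ be centered, and put $m=\dim\OO_C/(y)$. The slope of a branch is $\operatorname{ord}x/\operatorname{ord}y$. For each slope $u=a/b$, choose integers with $a\alpha+b\beta=1$ and put
\begin{equation}\label{eq:toric}
 x=\xi^a\eta^{-\beta},\qquad y=\xi^b\eta^\alpha,\qquad\text{so that}\quad \eta=y^a/x^b .
\end{equation}
On the branches of slope $u$, the function $\eta$ is a unit. These branches form a curve $C_u$ in the coordinates $(\xi,\eta)$, of some degree $d_u$. With $(n_u,m_u)=(d_ua,d_ub)$, the classical formula for a toric modification is $\delta(C)=\delta_0+\sum_u\delta(C_u)$, where
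\begin{equation}\label{eq:delta}
 2\delta_0=mn-m-n+\sum_ud_u-\sum_{u<u'}(m_un_{u'}-m_{u'}n_u).
\end{equation}
We have $\delta_0>0$ unless $C$ is smooth, so the following recursion terminates. We fix the translations used in it.

\begin{defi}\label{defi:Phi}
The symmetric function $\Phi_C$ is defined by three rules.
\begin{itemize}
\item[(a)] If $C$ is centered and smooth, then $\Phi_C=e_n/(1-t)$.
\item[(b)] If $C$ is centered and singular, with slopes $u_1<\dots<u_s$, then
\[
 \Phi_C=\varphi_{u_s}(\Phi_{C_{u_s}})\cdots\varphi_{u_1}(\Phi_{C_{u_1}})\,1 .
\]
\item[(c)] In general, $\Phi_C$ is the product of $\omega\,p_e[\omega\Phi_{C'}]$ over the points $C'$ of $C$. Here $e$ is the residue degree of $C'$, and the plethysm also raises $q$ and $t$ to the power $e$.
\end{itemize}
\end{defi}

For a real curve, $\Phi_C$ has coefficients in $\mathbb{Q}[q,t,(1-t^2)^{-1}]$.

\section{The skein module of symmetric braids}\label{sec:skein}

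In this section $q=-1/t$. Let $H_n$ be the Hecke algebra over $\K$, with $\sigma_i-\sigma_i^{-1}=t-t^{-1}$. Its Jucys--Murphy element $J_i=\sigma_{i-1}\cdots\sigma_1^2\cdots\sigma_{i-1}$ acts by $z_i^2$ on the seminormal vector of a standard tableau.

\subsection{Lusztig and Vogan's construction}

Let $\LV_n$ have a basis $\sa_w$ indexed by the involutions of $\mathfrak{S}_n$. For $s=s_i$ with $ws>w$, put
\begin{equation}\label{eq:LV}
\begin{aligned}
 &\sa_w\sigma_i=\sa_{sws},&&\sa_{sws}\sigma_i=\sa_w+(t-t^{-1})\sa_{sws}&&\text{if }sw\neq ws,\\
 &\sa_w\sigma_i=\sa_w-(1+t^{-1})\sa_{ws},\quad&&\sa_{ws}\sigma_i=(1-t)\sa_w+(t-1-t^{-1})\sa_{ws}\quad&&\text{if }sw=ws.
\end{aligned}
\end{equation}
Lusztig and Vogan~\cite{LV} proved that this is an $H_n$-module. Their generators are the $t\sigma_i$. Their basis is $(-1)^{c}t^{(\ell(w)-c)/2}\sa_w$, where $c$ is the number of $2$-cycles of $w$. Reversing words makes $\LV_n$ a left module too.

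\begin{prop}\label{prop:LV}
We have $\Sk_n=\LV_n\otimes_{H_n}\LV_n=\bigoplus_{\lambda\vdash n}\Sk_\lambda$, and each $\Sk_\lambda$ is a line. The full twist acts on $\Sk_\lambda$ by the product of the weights of $\lambda$. The flips $(x,y)\mapsto(\pm x,\pm y)$ act trivially.
\end{prop}

\begin{proof}
Write $x=e^{i\theta}$. A symmetric braid is a path of configurations in $\C$, for $0\leq\theta\leq\pi$, whose two ends are invariant under conjugation.

At $\theta=0$, order the points by $l(y)=\operatorname{Re}y-\operatorname{Im}y$. A point $y$ is determined by $l(y)$ and $l(\bar y)$. So a generic invariant configuration is given by arbitrary numbers $l_1<\dots<l_n$ and by the involution $w$ that conjugation induces. Such configurations form one convex cell $\sa_w$ for each $w$.

Consider the wall $l_i=l_{i+1}$, with $s=s_i$ and $ws>w$. If $sw\neq ws$, no collision occurs, and crossing the wall gives $\sa_w\sigma_i=\sa_{sws}$. If $sw=ws$, two real points collide and become a conjugate pair. The second skein relation then reads $\sa_{ws}(1+\sigma_i^{-1})=(1-t)\sa_w$. The first skein relation is the Hecke relation, and in its presence the wall relations are equivalent to~\eqref{eq:LV}. The same holds at $\theta=\pi$, using $\operatorname{Re}y+\operatorname{Im}y$. A generic isotopy meets only walls of codimension one, so $\Sk_n=\LV_n\otimes_{H_n}\LV_n$.

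At $t=1$, filter $\LV_n$ by the number $c$ of $2$-cycles. On the $c$th quotient, a permutation acts by conjugating $w$, with one sign for each $2$-cycle whose entries it puts in the opposite order. This module is the sum of the irreducibles whose shapes have $n-2c$ odd columns~\cite{IRS}. So $\LV_n$ contains each irreducible once, which gives the lines $\Sk_\lambda$.

Let $\phi(\sa_w)=\sa_{w_0ww_0}$. The map $\Theta(\sa)=\phi(\sa)\sigma_{w_0}$ is an endomorphism of $\LV_n$, and the full twist acts by $1\otimes\Theta$. Since $\Theta^2=\sigma_{w_0}^2$, the eigenvalue of $\Theta$ on $\lambda$ is $\pm\prod t^{j-i}$, the product being over the boxes $(i,j)$. At $t=1$ this eigenvalue is $(-1)^c$. It is also $\prod(-1)^{i-1}$, because $c=\sum_j\lfloor\lambda'_j/2\rfloor$. This determines the sign.

The flip of $y$ acts by $\phi\otimes\phi$, which is $\Theta^2\sigma_{w_0}^{-2}=1$ on each line. The flip of $x$ exchanges the two factors. It acts trivially because the invariant form on an irreducible $H_n$-module is symmetric.
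\end{proof}

\subsection{Ascending arcs}

A symmetric braid in $S^1\times\C^*$ defines an operator on $\Sk$: insert a given braid near $y=0$. By Proposition~\ref{prop:LV}, flips do not change this operator. The following braids are symmetric versions of the monotone links of Galashin and Lam~\cite{GL}.

For $\bc\in\Z^n$, put $S_i=c_1+\dots+c_i$. Choose a positive increasing function $r$ on $[0,n]$. Choose a function $Y$ with $Y(0)=0$, $Y(n)=S_n$, and $S_i-1<Y(i)<S_i$ for the integers $0<i<n$. The arc
\begin{equation}\label{eq:arc}
 X\longmapsto\big(e^{i\pi X},\,r(X)e^{i\pi Y(X)}\big),\qquad 0\leq X\leq n,
\end{equation}
and its conjugate form a symmetric braid on $n$ strands. Let $A_\bc$ be $1-t$ times its operator. Note that $A_{(0,\dots,0)}$ is multiplication by $(1-t)U_n$. Define $\Pi_\sT$ on $\Sk$ as in~\eqref{eq:E}, using the lines $\Sk_\lambda$ and putting $A_{(0)}$ in place of $e_1$.

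\begin{lemm}\label{lemm:arc}
The operator $A_\bc$ is given by the formula for $E_\bc$ in~\eqref{eq:E}.
\end{lemm}

\begin{proof}
The operator $A_{(0)}$ adds one box, by the branching rule, and $A_{(c)}$ is its conjugate by the $c$th power of the full twist. This settles $n=1$.

Now move $Y(i)$ close to $S_i$. The arc and its conjugate form a symmetric crossing there. Changing the crossing moves $Y(i)$ past $S_i$, and smoothing it cuts the arc in two. With $\varepsilon_i$ the unit vectors, we get
\[
 A_\bc+A_{\bc+\varepsilon_i-\varepsilon_{i+1}}=A_{(c_{i+1},\dots,c_n)}A_{(c_1,\dots,c_i)} .
\]
The sum in~\eqref{eq:E} satisfies the same relation, since $qt=-1$.

Fix $F\in\Sk_k$. Let $\Xi$ be the linear map on $\K[z_1^{\pm1},\dots,z_n^{\pm1}]$ that sends $z^\bc$ to the difference of the two operators, applied to $F$. Iterating the relation shows that $\Xi$ kills the ideal generated by $\prod_i(1+z_i/z_{i+1})$.

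On the other hand, adding $2\varepsilon_i$ to $\bc$ inserts $J_{k+i}$ at $\theta=\pi/2$, where the strands are ordered by radius. So $\Xi$ also kills the ideal generated by all $p(z_1^2,\dots,z_n^2)$ such that $p(J_{k+1},\dots,J_{k+n})=0$. Consecutive Jucys--Murphy elements never have the same eigenvalue on a tableau. So the two ideals have no common zero, and $\Xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:skein}]
The strands $y=r$ and $y=r'x$ exchange their radii by meeting at $x=1$. The relation $\sa_1\sigma_1-\sa_1=-(1+t^{-1})\sa_{s_1}$ from~\eqref{eq:LV} therefore gives
\[
 A_{(1)}A_{(0)}-A_{(0)}A_{(1)}=-M_1A_{(1,0)} .
\]
The $E_\bc$ satisfy this too, since it is $[D_1,p_1]=-M_1D_2$.

Let $\sT$ add two nonadjacent boxes of weights $z$ and $z'$ in this order, and let $\sT'$ add them in the other order. Using~\eqref{eq:E} and Lemma~\ref{lemm:arc}, we get on both $\Lambda_\K$ and $\Sk$:
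\[
 (z'-tz)(z'-qz)\,\Pi_\sT+(z-tz')(z-qz')\,\Pi_{\sT'}=0 .
\]
Both coefficients are nonzero, and such exchanges connect all standard tableaux of a given shape. So there is a well-defined linear map $\iota$ with $\iota(\Pi_\sT1)=\Pi_\sT1$ for all $\sT$. By construction it intertwines $\nabla$ with the full twist, and
\begin{equation}\label{eq:inter}
 \iota\circ E_\bc=A_\bc\circ\iota .
\end{equation}
The operator $E_{(0,\dots,0)}$ is multiplication by $e_n$~\cite{Ne2}. So $\iota(e_nF)=(1-t)U_n\,\iota(F)$, and $\iota$ is an algebra morphism.

In $\Sk$ we have $\Pi_\sT1=(1-t)^n\,\sa_1e_\sT\otimes\sa_1$, where $e_\sT\in H_n$ is the seminormal idempotent. By~\eqref{eq:LV}, the vector $\sa_1$ generates $\LV_n$. So for each shape, some $\sa_1e_\sT$ is nonzero. Seminormal vectors are not isotropic, so $\Pi_\sT1\neq0$ for this $\sT$. Hence $\iota$ is bijective.
\end{proof}

\section{The class of the link}\label{sec:links}

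\subsection{Cabling}

Let $L$ be a symmetric braid in the coordinates $(\xi,\eta)$, lying in a thin tube around $\eta=\eta_0\in\R^*$. Its image under~\eqref{eq:toric}, rescaled so that $|x|=1$, is a symmetric braid in $S^1\times\C^*$. We call it the {\it $u$-cable} of $L$.

\begin{lemm}\label{lemm:cable}
Under $\iota$, the operator of the $u$-cable of $L$ is $\varphi_u(\iota^{-1}L)$.
\end{lemm}

\begin{proof}
Using flips, we can assume $\eta_0>0$. Cabling preserves the relations~\eqref{eq:skein}. Since $|y|$ increases with $|\eta|$, it turns products into compositions. So it suffices to take $L=U_d$.

This braid comes from an ascending arc that runs just below the segment from $(0,0)$ to $(d,0)$. On arguments, \eqref{eq:toric} is linear of determinant $1$. So the image is an ascending arc just below the segment from $(0,0)$ to $(da,db)$. This is the arc of the sequence $\bc$ in~\eqref{eq:phi}, and we conclude by~\eqref{eq:inter}.
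\end{proof}

\subsection{Conjugate pairs}

Nonreal points involve ordinary closed braids. Identify $\Sk^\C=\bigoplus_nH_n/[H_n,H_n]$ with $\Lambda_\K$ by $h\mapsto\sum_\lambda\chi_\lambda(h)s_\lambda$. For $F$ of degree $n$, put
\[
 \jmath(F)=(-t)^{-n}F[X(1-t^2)]\in\Sk^\C .
\]
The next lemma is a form of the cabling formula of~\cite{MS}.

\begin{lemm}\label{lemm:complex}
If $C$ is a complex curve with $\gamma$ branches, then $\jmath\big(\Phi_C(t^{-2},t^2)\big)=(-t)^{-\gamma}L_C$.
\end{lemm}

\begin{proof}
Replace $\pi$ with $2\pi$ in~\eqref{eq:arc}, and close the arc radially. The resulting operator $B_\bc$ sends $h\in H_k$ to
\[
 h\,J_{k+1}^{c_1}\cdots J_{k+n}^{c_n}\,\sigma_{k+n-1}\cdots\sigma_{k+1}.
\]
In seminormal form, the diagonal entry of $\sigma_i$ is $(t-t^{-1})/(1-J_i/J_{i+1})$, and diagonal entries multiply in a product of distinct generators. At $(t^{-2},t^2)$, the function $\jmath(\tilde H_\lambda)$ is a multiple of $s_\lambda$, and $\jmath(e_1)=(t-t^{-1})s_1$. Comparing with~\eqref{eq:E} gives $\jmath\circ E_\bc=(t-t^{-1})B_\bc\circ\jmath$.

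In particular $\jmath(e_n/(1-t^2))=(-t)^{-1}U_n$, which is the smooth case. As in Lemma~\ref{lemm:cable}, $u$-cables act through $\varphi_u$. The link of a centered curve consists of the concentric $u$-cables of the points of the $C_u$, with larger slopes outside. The result follows by induction.
\end{proof}

Let $\dbl:\Sk^\C\to\Sk$ place a closed braid near $y=i$ and its conjugate near $y=-i$. It is an algebra morphism.

\begin{lemm}\label{lemm:double}
We have $\dbl(\jmath(p_k))=(-1)^k\iota(p_{2k})$.
\end{lemm}

\begin{proof}
Let $P_k\in H_k$ represent $p_k\in\Sk^\C$. We need a braid form of an identity of Morton~\cite{Mor}:
\begin{equation}\label{eq:morton}
 (J_{k+1}-1)P_k\equiv(t^k-t^{-k})\,\sigma_1\cdots\sigma_k\quad\text{modulo }[H_k,H_{k+1}].
\end{equation}
To check it, compare the traces on each block $\mu\subset\lambda$, where $J_{k+1}$ is a scalar $J$. If $g(\mu,\lambda)$ is the trace of $\sigma_1\cdots\sigma_k$ on this block, the claim is
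\[
 (t^k-t^{-k})\,g(\mu,\lambda)=(J-1)\langle p_k,s_\mu\rangle .
\]
This is clear for $k=1$. Assume it for $k$, and use the diagonal entries above. If $\lambda$ is not a hook, we get $g(\lambda,\nu)=0$. If $\lambda=(k+1-l,1^l)$, we get
\[
 g(\lambda,\nu)=(-1)^l\,\frac{(t-t^{-1})\,t^{k-2l}\,(1-1/J)}{(1-t^{2k-2l}/J)(1-t^{-2l}/J)},
\]
where $J$ now belongs to the box $\nu/\lambda$. Substituting the three possible values $J=1$, $t^{2k-2l+2}$, $t^{-2l-2}$ gives the claim for $k+1$.

Under $\iota$, the operator $D_j$ is $1-t$ times that of the curve $x=y^j$. This curve goes past $y=i$ once, from right to left. Put $P_k$ there, and let $h\in H_{k+1}$ encode the following tangle: the strand arrives, $h$ is performed, and the strand leaves below the $k$ others. The tangle depends only on $h$ modulo $[H_k,H_{k+1}]$.

Passing inside $P_k$ is $h=P_k$, and passing outside is $h=J_{k+1}P_k$. For $h=\sigma_1\cdots\sigma_k$, the strand just makes $k$ more turns in $x$. The conjugate picture occurs at $y=-i$. So for $G=\iota^{-1}(\dbl P_k)$, equation~\eqref{eq:morton} gives
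\[
 [D_j,G]=(t^k-t^{-k})D_{j+2k}\qquad(j\geq1).
\]

Since $M_{2k}=-(t^k-t^{-k})^2$, the function $G'=(t^k-t^{-k})G+p_{2k}$ commutes with these $D_j$. Let $\sum_rG'_rz^{-r}$ be its image under the translation $p_r\mapsto p_r+(-1)^rM_rz^{-r}$. Then $\sum_{r\geq1}G'_re_{j+r}=[D_j,G']1=0$. Taking $j$ large gives $G'_r=0$ for $r\geq1$. The translation vectors span all directions as $z$ varies, so $G'$ is constant, hence zero. Finally, $\jmath(p_k)=(-1)^{k-1}(t^k-t^{-k})P_k$.
\end{proof}

\begin{prop}\label{prop:link}
For every real curve, $\iota(\Phi_C|_{q=-1/t})=(-t)^{-\gamma}L_C$.
\end{prop}

\begin{proof}
We follow Definition~\ref{defi:Phi}. In case (a), the link is a flip of $U_n$.

In case (c), $L_C$ is the product of the links of the points. At a conjugate pair, $\omega p_2\omega$ sends $p_k$ to $(-1)^kp_{2k}$ and $(q,t)$ to $(t^{-2},t^2)$. So Lemmas~\ref{lemm:complex} and~\ref{lemm:double} apply.

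In case (b), move each conjugate pair of points of $C_u$ close to $\R^*$, and move the points to distinct radii. Then $L_C$ consists of their concentric $u$-cables, with larger slopes outside. We conclude by Lemma~\ref{lemm:cable} and induction.
\end{proof}

\section{A quotient of the affine Hecke algebra}\label{sec:hecke}

Now $q$ and $t$ are independent again. Let $\HH_m$ be the polynomial part of the affine Hecke algebra of $\operatorname{GL}_m$. It has generators $T_1,\dots,T_{m-1}$ and $X_1,\dots,X_m$, with $(T_i-Q)(T_i+1)=0$ and $T_iX_iT_i=QX_{i+1}$. It is graded by the degree in $X$, and it contains $\HH_{m'}\otimes\HH_{m-m'}$. Let $\be_d=\frac1{[d]_Q!}\sum_{w\in\mathfrak{S}_d}T_w$.

\begin{defi}
The space $V_m$ is the quotient of $\HH_m$ by the linear relations
\begin{align}
 T_ih&\equiv hT_i&&(h\in\HH_m),\label{eq:R1}\\
 X_1X_2h+Qt^2\,hX_1X_2&\equiv(1+Q)t\,X_2hX_1&&(h\in\be_2\HH_m\be_2).\label{eq:R2}
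\end{align}
\end{defi}

Each curve will give a linear form on $V_m$. In this section we find a basis of $V_m$, modeled on the straight elements of He and Nie~\cite{HN}.

\begin{lemm}\label{lemm:dim}
In degree $n$, the dimension of $V_m$ is at most the number of multisets of pairs $(m_j,n_j)$, with $m_j\geq1$ and $n_j\geq0$, whose sum is $(m,n)$.
\end{lemm}

\begin{proof}
By semicontinuity we can put $Q=1$ and keep $t$ generic. Then $\HH_m=\K[X]\rtimes\mathfrak{S}_m$. Let $\partial_ih=X_ih-t\,hX_i$. Modulo conjugation by $\mathfrak{S}_m$, relation~\eqref{eq:R2} says that $\partial_i\partial_j(h+(i\,j)h)\equiv0$ for all $h$ and $i\neq j$.

On $\K[X]w$, the map $\partial_i$ is multiplication by $Y_i=X_i-tX_{w(i)}$, and the $Y_i$ form a basis of the linear forms. If $i$ and $j$ lie in the same cycle of $w$, then $(i\,j)w$ has more cycles. So modulo permutations with more cycles, we only need monomials in the $Y_i$ that use one index in each cycle. Up to conjugation, such an element is determined by the length and the exponent of each cycle.
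\end{proof}

\subsection{The map to the shuffle algebra}

Let $\HH_m$ act on functions of $z$, with $X_i=z_i$ and
\begin{equation}\label{eq:T}
 T_i=\frac{Q-1}{1-z_i/z_{i+1}}+\frac{z_i/z_{i+1}-Q}{1-z_i/z_{i+1}}\,s_i .
\end{equation}
The symmetrizer then acts by the standard formula
\begin{equation}\label{eq:sym}
 \be_d=\frac1{[d]_Q!}\prod_{i<j\leq d}\frac{Qz_j-z_i}{z_j-z_i}\sum_{w\in\mathfrak{S}_d}\operatorname{sgn}(w)\,w .
\end{equation}
Define
\[
 N(z,z')=\prod_{i<j}\Big(1-t\frac{z_i}{z'_j}\Big)\Big(q-\frac{z_j}{z'_i}\Big),\qquad
 W=\prod_{i<j}\frac{1-Qz_i/z_j}{(1-z_i/z_j)^2(1-z_j/z_i)} .
\]
The function $N$ comes from the nonsymmetric Hall--Littlewood Cauchy kernel of~\cite{BH1}. For $h\in\HH_m$ acting on the variables $z$, put
\[
 \widehat h=\Sym\big[W\cdot(hN)|_{z'=z}\big].
\]

\begin{lemm}\label{lemm:hat}
This defines a linear map $V_m\to\Sh_m$. It sends $h\otimes h'$ to $\widehat h*\widehat{h'}$, and $h_\mu(X)\be_m$ to $h_\mu(z)\Gamma_m$.
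\end{lemm}

\begin{proof}
{\it Relations.} We have $1+T_i=(Qz_{i+1}-z_i)\partial$, where $\partial=(z_{i+1}-z_i)^{-1}(1-s_i)$. It follows that $T_i$, like $X_i$, is self-adjoint for the form $\Sym[W\phi\psi]$. So a generator on the left of $h$ can be made to act on $z'$ instead.

Take $i=1$ to lighten the notation, and use primes for operators on $z'$. Up to a factor symmetric in $z_1,z_2$ and in $z'_1,z'_2$, the kernel $N$ is
\[
 N_0=Z-tz_1z'_1-Qtz_2z'_2,\qquad Z=z'_1z'_2+Qt^2z_1z_2 .
\]
Both $(1+T_1)N_0$ and $(1+T'_1)N_0$ equal $-t(Qz_2-z_1)(Qz'_2-z'_1)$, which gives~\eqref{eq:R1}. Moreover $\partial\partial'N_0=-(1+Q)t$ and $\partial\partial'(z_1z'_2N_0)=-Z$. So $\be_2\be'_2$ kills $(Z-(1+Q)tz_1z'_2)N$, which gives~\eqref{eq:R2}.

{\it Wheel conditions.} The numerator of $\widehat h$ is symmetric with at most simple poles at $z_i=z_j$, so it is a Laurent polynomial. A wheel is $\{\alpha,t\alpha,Qt\alpha\}$ or $\{\alpha,Q\alpha,Qt\alpha\}$, and we take the other variables generic. The weight $W$ vanishes on any ordering in which a value precedes $Q$ times itself.

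For the first wheel, we can thus assume that $Qt\alpha$ precedes $t\alpha$ in $z'$. Then $N(z,z')=0$ wherever $\alpha$ stands in $z$. For the second wheel, we can assume that $Q\alpha$ precedes $\alpha$ in $z$. By~\eqref{eq:T}, every exchange with nonzero coefficient preserves this property. On such orderings, $N(z,z')=0$ wherever $Qt\alpha$ stands in $z'$.

{\it Products.} The factors of $N$ that mix the two groups of variables are symmetric in each group. At $z'=z$ they combine with those of $W$ into $\prod\zeta(z_i/z_j)$.

{\it The symmetrizer.} The kernel $N$ has degree $m-1$ in each $z_i$, so its antisymmetrization is $\prod_{i<j}(z_j-z_i)$ times a function of $z'$. At $z=z'/t$ only the identity permutation contributes. So this function is $\prod_{i<j}(z'_i-Qz'_j)/(Qz'_iz'_j)$. Now~\eqref{eq:sym} and $\Sym\prod_{i<j}\frac{Qz_j-z_i}{z_j-z_i}=[m]_Q!$ give $\widehat{\be_m}=\Gamma_m$.
\end{proof}

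\subsection{Straight elements}

Let $u=a/b\geq0$ and $m=db$. Cut $\{1,\dots,m\}$ into $b$ consecutive blocks of size $d$. Define
\[
 R_d=Q^{-(b-1)\binom d2}X_1\cdots X_d\,(T_d\cdots T_{m-1})\cdots(T_1\cdots T_{m-d}),\qquad
 g_{d,u}=Q^{-d(a+1)(b-1)/2}R_d^{\,a}\,\be_d .
\]
The wiring diagram of $R_d$ carries the first block across the others to the last position.

\begin{lemm}\label{lemm:straight}
The assignment $e_d\mapsto\widehat{g_{d,u}}$ defines a bialgebra isomorphism $\Lambda\to\BB_u$.
\end{lemm}

\begin{proof}
Multiply $k$ of the variables by $\Omega\to\infty$, and call them large. Fix a term of $\Sym$, and let $S$ be the set of places of the large variables. Put $\wt(S)=\frac1b\sum_{i\in S}\lceil i/d\rceil$.

Expand the $T_i$ from left to right by~\eqref{eq:T}. At each crossing, the two variables either follow their wires or stay in place. All coefficients are bounded. A stay with a large variable on the left and a small one on the right costs a factor $\Omega^{-1}$. Call a crossing {\it mixed} if exactly one of its variables is large.

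We claim that a term of $R_d$ leading from $S$ to $S'$ has order at most
\[
 k/b+\wt(S')-\wt(S)
\]
in $\Omega$, with strict inequality if it contains a mixed stay. Without mixed stays, both quantities equal the number of large variables in the first block. A mixed stay moves a large variable to another wire. If this variable was on the right, it moves to a wire that ends in the last block, so $\wt(S')$ increases. If it was on the left, $\wt(S')$ decreases by less than $1$ while the order decreases by $1$. This proves the claim.

The factor $\be_d$ has bounded coefficients and preserves $\wt$. Let $S''$ be the final set of large places, after $R_d^{\,a}\be_d$. The factors of $N$ of order $1$ are indexed by $i\in S''$ and $j\notin S$ with $i\neq j$. So $WN$ has order $-|S''\setminus S|$. Since $\wt(S'')-\wt(S)\leq\frac{b-1}b|S''\setminus S|$, the total order is at most $uk$. Thus $\widehat{g_{d,u}}\in\BB_u$.

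Equality requires $S''=S$ and no mixed stay. In that case, $S$ agrees outside the first block with its own rotation by $a$ blocks. As $a$ and $b$ are coprime, all blocks then carry the same pattern, say with $d'$ small and $d''$ large variables. In the limit:
\begin{itemize}
\item Each $R_d$ has $d'd''(b-1)$ mixed exchanges with coefficient $-1$, and as many with coefficient $-Q$. So it becomes $R_{d'}\otimes R_{d''}$.
\item The product of the mixed factors of $WN$ tends to $1$, because $qtQ=1$.
\item By~\eqref{eq:sym}, $\be_d$ becomes $Q^{j}\binom d{d'}_Q^{-1}\be_{d'}\otimes\be_{d''}$, where $j$ counts the pairs in the pattern with a small variable before a large one.
\end{itemize}
Summing over patterns gives $\Delta_u\widehat{g_{d,u}}=\sum\widehat{g_{d',u}}\otimes\widehat{g_{d'',u}}$. So we have a bialgebra morphism.

It remains to see that $p_d$ has a nonzero image. Evaluate at $z^0=(Q^{m-1},\dots,Q,1)$. The weight $W$ vanishes on all other orderings of $z^0$, and $(T_i\phi)(z^0)=-\phi(z^0)$. So $h\mapsto\widehat h(z^0)$ is a nonzero multiple of a character with $T_i\mapsto-1$. It kills the image of $e_\mu$ exactly when $\mu\neq1^d$, and the coefficient of $e_1^d$ in $p_d$ is $1$.
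\end{proof}

For a finite family $\bmu=(\mu^u)_{u\geq0}$ of partitions, let $g_\bmu$ be the tensor product of the $g_{d,u}$ over the parts $d$ of the $\mu^u$, in increasing order of slopes.

\begin{prop}\label{prop:basis}
The $g_\bmu$ form a basis of $\bigoplus_mV_m$.
\end{prop}

\begin{proof}
Their images in $\Sh$ are independent, by Lemmas~\ref{lemm:hat} and~\ref{lemm:straight} and Theorem~\ref{theo:negut}. In each degree, their number is the bound of Lemma~\ref{lemm:dim}.
\end{proof}

\section{Counting ideals over a finite field}\label{sec:count}

Let $C$ be a curve over a field $k$ with $Q$ elements, so that $q=1/(Qt)$. Define $\Psi_C$ by~\eqref{eq:Psi}, with the number of $k$-points in place of $\chi$. This number does not depend on the order of the parts of $\mu$, because the Hall algebra is commutative.

The ring $\OO_C$ is Gorenstein. By duality, we can therefore count chains between $\LL$ and $x\LL$ instead, where $\LL$ is a fractional ideal containing $1$. The colength becomes $\ell(\LL)=\dim\LL/\OO_C$.

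Suppose that $C$ is centered. Its ring of fractions $\mathcal{K}$ has dimension $m$ over $k((y))$. Consider complete chains of $k[[y]]$-lattices $\LL_i\supset\LL_{i+1}$ in $\mathcal{K}$, with $\LL_{i+m}=y\LL_i$. As usual, $\HH_m$ is an algebra of functions on pairs of chains. The element $T_i$ changes exactly $\LL_i$, and
\[
 \rho=Q^{1-m}X_1T_1\cdots T_{m-1}
\]
is the shift $\LL'_i=\LL_{i+1}$. Define
\[
 \tau(h)=\sum_{\LL\,:\,1\in\LL_0}t^{\ell(\LL_0)}\,h(\LL,x\LL).
\]
Only chains with $x\LL_0\subset\LL_0$ contribute, so this is a power series in $t$.

\begin{lemm}\label{lemm:tau}
The form $\tau$ satisfies~\eqref{eq:R1} and~\eqref{eq:R2}, and $\tau(h_\mu(X)\be_m)=\langle\Psi_C,e_\mu\rangle$.
\end{lemm}

\begin{proof}
The first relation holds because $T_i$ does not move $\LL_0$.

Define $\tau_j$ like $\tau$, with the condition $1\in\LL_j$. Then $\tau_j(h)=t^j\tau(\rho^{-j}h\rho^j)$. If $h=\be_2h\be_2$, the value $h(\LL,x\LL)$ does not depend on $\LL_1$. Given $1\in\LL_0$, all $Q+1$ choices of $\LL_1$ contain $1$ if $1\in\LL_2$, and exactly one does otherwise. So
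\[
 (1+Q)\tau_1(h)=\tau_0(h)+Q\tau_2(h).
\]
Now $\rho^j$ is $X_1\cdots X_j$ times a unit of the finite Hecke algebra. Replacing $h$ with $X_1X_2h$ gives~\eqref{eq:R2}.

By the Satake isomorphism~\cite[Chapter~V]{Mac}, $[m]_Q!\,h_r(X)\be_m$ is the indicator function of ``$\LL'_0\subset\LL_0$ with codimension $r$''. Lattices between $\LL_0$ and $x\LL_0$ are automatically $\OO_C$-modules. The last statement follows.
\end{proof}

\begin{lemm}\label{lemm:descent}
If $|\mu^u|=d_u$ for all $u$, then $\tau(g_\bmu)=(Qt)^{\delta_0}\prod_u\langle\Psi_{C_u},e_{\mu^u}\rangle$. Otherwise $\tau(g_\bmu)=0$.
\end{lemm}

\begin{proof}
We can assume that $g_\bmu$ has degree $n$. Let $g_{d_j,u_j}$ be its factors, with $u_j=a_j/b_j$.

View $\rho$ and the $Q^{-1/2}T_i$ as braids in an annulus. Then $Q^{-(m-1)/2}X_i$ has its strands on concentric circles, and the $i$th strand makes one turn. So $g_\bmu$ is $Q^{(mn-m-n+\sum d_j)/2}$ times the following braid. The $j$th circle carries $b_j$ equally spaced ribbons of $d_j$ strands, which turn at speed $u_j$, and one of these ribbons carries $\be_{d_j}$.

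By~\eqref{eq:R1}, we can put the idempotent on every ribbon. We can also start the ribbons at the angles $\Theta_j=\theta_j+b_j^{-1}\Z$ modulo $1$, with generic $\theta_j$. Now project to the angle. The speed increases weakly with $j$, so all crossings are positive, and two lifted strands cross at most once. Hence the braid is $Q^{-\ell(w)/2}T_w$ for an affine permutation $w$, with
\[
 \ell(w)=\sum_{j<j'}d_jd_{j'}(b_ja_{j'}-b_{j'}a_j).
\]
When $|\mu^u|=d_u$ for all $u$, the total power of $Q$ is $\delta_0$, by~\eqref{eq:delta}.

It remains to count partial chains $\LL$ such that $(\LL,x\LL)$ has relative position $w$. Encode such a chain by an additive norm $\nu$ on $\mathcal{K}$, with $\nu(yv)=\nu(v)+1$ and $\LL_0=\{\nu\geq0\}$. Its graded space has dimension $d_j$ in each degree of $\Theta_j$. The position is $w$ exactly when there is a basis, orthogonal for both $\nu$ and $\nu\circ x$, such that
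\[
 \nu(xv)=\nu(v)+u_j\quad\text{for each basis vector $v$ with }\nu(v)\in\Theta_j .
\]

We now use a Hodge--Newton decomposition, as in~\cite{GHKR}. Let $u=a/b$ be the least of the $u_j$, and let $\Theta$ be the union of the $\Theta_j$ with $u_j=u$. Multiplication by $x^b/y^a$ does not decrease $\nu$. On the graded space, it is invertible in the degrees of $\Theta$ and zero in the others. The limit of $(x^b/y^a)^{N!}$ is the idempotent of the branches of slope $u$. This idempotent does not decrease $\nu$, and it induces the projection on the degrees of $\Theta$. So $\nu$ splits orthogonally along it.

Relative positions add under orthogonal sums. By induction, $\nu$ is an orthogonal sum over slopes, with $\nu(xv)=\nu(v)+u$ on the part of slope $u$. In particular $|\mu^u|=d_u$. Conversely, every such sum has position $w$.

On the part of slope $u$, the condition says that $\nu(\eta v)=\nu(v)$ and $\nu(\xi v)=\nu(v)+1/b$. Such a norm is a chain of $\OO_{C_u}$-modules between some $\LL_{0,u}$ and $\xi\LL_{0,u}$, of type $\mu^u$ up to order. Finally, $1\in\LL_0$ if and only if $1\in\LL_{0,u}$ for all $u$, and then $\ell(\LL_0)=\delta_0+\sum_u\ell(\LL_{0,u})$.
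\end{proof}

We need one more identity. Let $r(I)$ be the minimal number of generators of an ideal $I$. It is the number of Jordan blocks of $y$ on $I/xI$. Invariant flags in $I/xI$ are counted by a modified Hall--Littlewood function, whose value at $1-v$ is a known product~\cite[Chapter~III]{Mac}. This gives, for centered $C$,
\begin{equation}\label{eq:gens}
 (\omega\Psi_C)[1-v]=\sum_It^{\dim\OO_C/I}\prod_{i=0}^{r(I)-1}(1-Q^iv).
\end{equation}
At $v=t$, the product is $\sum_{J\subset I}\operatorname{Mob}(J,I)\,t^{\dim I/J}$, where $\operatorname{Mob}$ is the M\"obius function of the lattice of ideals. Summing first over $I$ gives
\begin{equation}\label{eq:one}
 \epsilon(\Psi_C)=1 .
\end{equation}

\begin{prop}\label{prop:count}
We have $\Psi_C=q^{-\delta}\Phi_C$ for every curve over $k$, provided that $Q$ is large in terms of the degrees $m,n$ met in the recursion.
\end{prop}

\begin{proof}
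We show that $q^\delta\Psi_C$ obeys Definition~\ref{defi:Phi}. Rule (a) holds because a smooth centered curve has one chain of each type and colength. Rule (c) holds because chains split along the points of $C$, and dimensions over a residue field of degree $e$ get multiplied by $e$.

For rule (b), let $\theta_u:\Lambda\to\BB_u$ be the inverse adjoint of the isomorphism of Lemma~\ref{lemm:straight}. It is again a bialgebra isomorphism. So $\theta_u=\psi_u\circ\kappa_u$, where $\kappa_u$ is an automorphism of $\Lambda$ that rescales each $p_d$. Put
\[
 P=\theta_{u_1}(\Psi_{C_{u_1}})*\dots*\theta_{u_s}(\Psi_{C_{u_s}}).
\]
By Lemma~\ref{lemm:descent} and Theorem~\ref{theo:negut}, we have $\tau(h)=q^{-\delta_0}(P,\widehat h)$ for every $h=g_\bmu$.

By Proposition~\ref{prop:basis}, $h_\mu(X)\be_m$ is a finite combination of the $g_\bmu$ and of relations, with coefficients in $\mathbb{Q}(Q,t)$. This combination specializes for all large $Q$. So the equality also holds for $h=h_\mu(X)\be_m$. Lemmas~\ref{lemm:hat} and~\ref{lemm:tau} and equation~\eqref{eq:grid} then give
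\[
 \Psi_C=q^{-\delta_0}\,\varphi_{u_s}(\kappa_{u_s}\Psi_{C_{u_s}})\cdots\varphi_{u_1}(\kappa_{u_1}\Psi_{C_{u_1}})\,1 .
\]

To find $\kappa_u$, take for $C$ the branch with $C_u=\{\xi=(\eta-1)^d\}$, so that $\Psi_{C_u}=e_d/(1-t)$. Equation~\eqref{eq:one} and Lemma~\ref{lemm:eps} give $\epsilon(\kappa_ue_d)=1-t=\epsilon(e_d)$. This holds for infinitely many $Q$, hence identically. So $\epsilon\circ\kappa_u=\epsilon$. Since $\epsilon(p_d)\neq0$, the map $\kappa_u$ is the identity.
\end{proof}

\section{Real points}\label{sec:real}

We use Serre's principle that counting points at $Q=-1$ gives the Euler characteristic of the real locus~\cite{Ser}.

\begin{lemm}\label{lemm:serre}
Let $A\subset\R$ be a finitely generated ring, $Y$ a quasiprojective $A$-scheme, and $p$ a Laurent polynomial over $\mathbb{Q}$. Suppose that $\#Y(k)=p(Q)$ for every residue field $k$ of $A$ of large finite order $Q\equiv3\pmod 4$. Then $\chi(Y(\R))=p(-1)$.
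\end{lemm}

\begin{proof}
Fix a prime $l$. After localizing, we can assume that $A$ is normal, that $2l$ and all small primes are invertible, and that the compactly supported $l$-adic cohomology of the fibers is lisse. Its alternating trace is a continuous function on $\pi_1(\operatorname{Spec}A)$.

Consider the open set of elements that move $\sqrt{-1}$. By Chebotarev's theorem~\cite[Chapter~9]{Ser}, the Frobenius elements with $Q\equiv3\pmod4$ are dense in it. So on this set, the trace is $p$ evaluated at the inverse of the cyclotomic character. Complex conjugation lies in this set, and its cyclotomic character is $-1$. By the Lefschetz formula, its trace is $\chi(Y(\R))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Fix $\ell$ and $\mu$. Both $C^{[\ell]}_\mu$ and the Newton recursion depend only on a finite jet of $f$, so we can assume that $f$ is a polynomial. The recursion involves finitely many complex numbers, some of which must be nonzero. Choose a finitely generated $A\subset\R$ over which $f$ is defined, such that $A[i]$ contains these numbers and the inverses of the nonzero ones.

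Let $k$ be a residue field of $A$ with $Q\equiv3\pmod4$. Then $k[i]$ is the quadratic extension of $k$, and conjugation becomes Frobenius. So the reduction of $C$ has the same recursion, with the same residue degrees, the same $\delta$ and the same $\Phi_C$.

By Proposition~\ref{prop:count}, for large $Q$ the number $\#C^{[\ell]}_\mu(k)$ is the coefficient of $t^\ell$ in $(Qt)^\delta\langle\Phi_C,e_\mu\rangle|_{q=1/(Qt)}$. This coefficient is a Laurent polynomial in $Q$. Lemma~\ref{lemm:serre} now gives
\[
 \Psi_C=(-t)^\delta\,\Phi_C|_{q=-1/t},
\]
and we conclude by Proposition~\ref{prop:link}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:OS}]
We have $\tr(\iota(F))=(\omega F)[1-v]$, since both sides are multiplicative and send $e_k$ to $1-v$. The products in~\eqref{eq:gens} form a basis of $\mathbb{Q}[Q^{\pm1}][v]$ over $\mathbb{Q}[Q^{\pm1}]$. So the number of points of each $C^{[\ell],r}$ over the fields above is a Laurent polynomial in $Q$. By Lemma~\ref{lemm:serre}, equation~\eqref{eq:gens} holds over $\R$, with $Q=-1$ and with $\chi$ in place of cardinality. It remains to apply $\tr$ to Theorem~\ref{theo:main}.
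\end{proof}

\section{Final remarks and perspective}\label{sec:final}

\begin{itemize}
\item For $y^n=x^{n+1}$, our theorems give $(1-t)\Psi_C=(-t)^{\binom n2}\nabla e_n|_{q=-1/t}$. So for large $\ell$, the numbers $\chi(C^{[\ell]}_\mu(\R))$ are, up to the sign $(-1)^{\binom n2}$, the coefficients of the reflection character in the conjecture of~\cite{JV}. For $\mu=1^n$ one finds the Euler number $E_n$ of~\cite{CJV}. It would be interesting to attach to every real branch a simplicial complex with a reflection that realizes these numbers.
\item The Lusztig--Vogan module exists for every finite Coxeter group. One can ask whether it computes the character of Gordon's ring at $qt=-1$. This would deform the Springer numbers that appear in~\cite{JV}.
\item Complex conjugation acts on the cohomology of $C^{[\ell]}_\mu(\C)$, and Theorem~\ref{theo:main} computes its Lefschetz number. We do not know whether the Betti numbers of $C^{[\ell]}_\mu(\R)$ are also determined by the symmetric link.
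\end{itemize}

\begin{thebibliography}{99}\small
\bibitem{BH1} J.~Blasiak, M.~Haiman, J.~Morse, A.~Pun, G.~Seelinger: A shuffle theorem for paths under any line. {\it Forum Math. Pi} 11 (2023).
\bibitem{BH2} J.~Blasiak, M.~Haiman, J.~Morse, A.~Pun, G.~Seelinger: A proof of the Extended Delta Conjecture. {\it Forum Math. Pi} 11 (2023).
\bibitem{BS} I.~Burban, O.~Schiffmann: On the Hall algebra of an elliptic curve, I. {\it Duke Math. J.} 161 (2012).
\bibitem{CD} I.~Cherednik, I.~Danilenko: DAHA and iterated torus knots. {\it Algebr. Geom. Topol.} 16 (2016).
\bibitem{CL} C.~Collari, P.~Lisca: A polynomial invariant of strongly involutive links. arXiv:2606.21471.
\bibitem{CJV} S.~Corteel, M.~Josuat-Verg\`es, A.~Vanden Wyngaerd: Combinatorics of the Delta conjecture at $q=-1$. {\it Algebr. Comb.} 7 (2024).
\bibitem{GL} P.~Galashin, T.~Lam: Monotone links in DAHA and EHA. arXiv:2307.16794.
\bibitem{GHKR} U.~G\"ortz, T.~Haines, R.~Kottwitz, D.~Reuman: Affine Deligne--Lusztig varieties in affine flag varieties. {\it Compos. Math.} 146 (2010).
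\bibitem{Hai} M.~Haiman: Vanishing theorems and character formulas for the Hilbert scheme of points in the plane. {\it Invent. Math.} 149 (2002).
\bibitem{HN} X.~He, S.~Nie: Minimal length elements of extended affine Weyl groups. {\it Compos. Math.} 150 (2014).
\bibitem{IRS} N.~Inglis, R.~Richardson, J.~Saxl: An explicit model for the complex representations of $S_n$. {\it Arch. Math.} 54 (1990).
\bibitem{JV} M.~Josuat-Verg\`es: Cluster parking functions II: $q,t$-dihedral sieving via diagonal coinvariants. arXiv:2607.04999.
\bibitem{KTr} O.~Kivinen, M.-T.~Trinh: The Hilb-vs-Quot conjecture. {\it J. Reine Angew. Math.} 828 (2025).
\bibitem{KT} O.~Kivinen, C.-C.~Tsai: Shalika germs for tamely ramified elements in $GL_n$. arXiv:2209.02509.
\bibitem{LV} G.~Lusztig, D.~Vogan: Hecke algebras and involutions in Weyl groups. {\it Bull. Inst. Math. Acad. Sin.} 7 (2012).
\bibitem{Mac} I.~G.~Macdonald: {\it Symmetric Functions and Hall Polynomials}, 2nd ed. Oxford, 1995.
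\bibitem{Mau} D.~Maulik: Stable pairs and the HOMFLY polynomial. {\it Invent. Math.} 204 (2016).
\bibitem{Mor} H.~Morton: Power sums and Homfly skein theory. {\it Geom. Topol. Monogr.} 4 (2002).
\bibitem{MS} H.~Morton, P.~Samuelson: The HOMFLYPT skein algebra of the torus and the elliptic Hall algebra. {\it Duke Math. J.} 166 (2017).
\bibitem{Mot} Motivic polynomiality and elliptic Hall operators for plane branches. arXiv:2612.10126.
\bibitem{Ne1} A.~Negu\c{t}: The shuffle algebra revisited. {\it Int. Math. Res. Not.} (2014).
\bibitem{Ne2} A.~Negu\c{t}: Moduli of flags of sheaves and their $K$-theory. {\it Algebr. Geom.} 2 (2015).
\bibitem{Ob} A.~Oblomkov: Cabling and equisingularity for lattice counts on plane curve singularities. arXiv:2611.39280.
\bibitem{ORS} A.~Oblomkov, J.~Rasmussen, V.~Shende: The Hilbert scheme of a plane curve singularity and the HOMFLY homology of its link. {\it Geom. Topol.} 22 (2018).
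\bibitem{OS} A.~Oblomkov, V.~Shende: The Hilbert scheme of a plane curve singularity and the HOMFLY polynomial of its link. {\it Duke Math. J.} 161 (2012).
\bibitem{Ser} J.-P.~Serre: {\it Lectures on $N_X(p)$}. CRC Press, 2012.
\end{thebibliography}

\end{document}
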